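\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title[Embeddings in Conjugacy Separable Groups]{A Higman Embedding Theorem for Conjugacy Separable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group embeds in a finitely presented conjugacy separable group, with non-conjugate elements remaining non-conjugate, if and only if it is recursively presented and its conjugacy classes are separated by a computable sequence of finite quotients. The same holds for countable groups and computable embeddings. As a consequence, a single finitely presented conjugacy separable group contains all finitely generated linear groups.
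\end{abstract}
\maketitle

\section*{Introduction}

By Higman's theorem \cite{Hig}, the only constraint that a finite presentation puts on finitely generated subgroups is that they be recursively presented. Further constraints appear when the finitely presented group is required to have many finite quotients. Rauzy studied these constraints in \cite{Rau1,Rau2}, with a view to a corrected Higman theorem for residually finite groups. In this article we prove such a theorem for the stronger property of conjugacy separability.

Let us first recall where the constraints come from. A group $H$ is \emph{conjugacy separable} if any two non-conjugate elements have non-conjugate images in some finite quotient. If $H$ is also finitely presented, its finite quotients can be listed, and McKinsey's algorithm solves its conjugacy problem \cite{McK,Mos}. Now let $G$ be a finitely generated \emph{Frattini subgroup} of $H$, which means that elements of $G$ that are conjugate in $H$ are already conjugate in $G$. Then $G$ inherits two properties.
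\begin{enumerate}
\item Its relations can be enumerated.
\item The finite quotients of $H$ restrict to a computable list of finite quotients of $G$ which separates the conjugacy classes of $G$.
\end{enumerate}
The list in (2) need not contain all the finite quotients of $G$. This leads to the following analogue of the effective residual finiteness of \cite{Rau2}. Countable groups always come with a finite or infinite sequence of generators, and a morphism is \emph{computable} if the images of the generators can be computed.

\begin{defn}\label{def:ecs}
A countable group $G$ is \emph{effectively conjugacy separable} if there is a computable sequence of morphisms $f_i\colon G\to G_i$, to finite groups given by their Cayley tables, such that any two non-conjugate elements of $G$ have non-conjugate images in some $G_i$.
\end{defn}

Our main result is that there is no other constraint.

\begin{thm}\label{thm:main}
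A finitely generated group is a Frattini subgroup of a finitely presented conjugacy separable group if and only if it is recursively presented and effectively conjugacy separable.

More generally, a countable group has a computable Frattini embedding in a finitely presented conjugacy separable group if and only if it satisfies these two conditions.
\end{thm}

The countable case also embeds groups that are not themselves conjugacy separable, such as $\mathrm{SL}_n(\Z)$ for $n\geq3$ \cite{Ste}.

\begin{thm}\label{thm:linear}
There is a finitely presented conjugacy separable group that contains $\GL_n(R)$ for every $n$ and every finitely generated commutative ring $R$. In particular, it contains every finitely generated linear group.
\end{thm}

Theorem \ref{thm:main} is a profinite counterpart of the solution of Collins' problem by Olshanskii and Sapir \cite{OS1,OS2}: a finitely generated group has solvable conjugacy problem if and only if it is a Frattini subgroup of a finitely presented group with solvable conjugacy problem. Their construction uses $S$-machines and does not address finite quotients; ours is independent of it. The word ``effectively'' cannot be removed from Theorem \ref{thm:main}, since Vandeputte \cite{Van} has built a finitely generated conjugacy separable group with solvable word problem and unsolvable conjugacy problem. It can be removed for groups with computable finite quotients (CFQ) in the sense of \cite{Rau1}, because all their finite quotients can be listed.

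\begin{cor}
A recursively presented conjugacy separable group with CFQ is a Frattini subgroup of a finitely presented conjugacy separable group.
\end{cor}

This applies to the first Grigorchuk group and to the lamplighter group; see \cite[Section 4]{Rau1} for CFQ and \cite{BFP} for conjugacy separability.

The proof does not attempt to understand conjugacy in a group that simulates a machine. Such groups are only used to build a quotient of a hyperbolic group, and they are not among the vertex groups of the final amalgam. Several ingredients have known sources. We use Higman's rope trick \cite{Hig} and Rips' construction \cite{Rips}. Simulating a machine in a residually finite module is an idea of Kharlampovich, Myasnikov and Sapir \cite{KMS}, and we derive commutation relations in the spirit of Baumslag \cite{Bau}. The relevance of separable cyclic subgroups to conjugacy in fibre products was observed in \cite{MM,Min2}. Malnormal Higman embeddings, without control of finite quotients, were first obtained by Wagner \cite{Wag}, by another method.

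The first section collects facts on profinite topologies. The second shows that the rope trick produces a conjugacy separable group when it is applied to a subgroup that is malnormal in a strong sense. The third section builds Higman embeddings that respect a given profinite topology, and the fourth makes them malnormal. Theorems \ref{thm:main} and \ref{thm:linear} are proved in the last section.

As in \cite{Rau1}, we abbreviate ``recursively presented'' to \emph{re}.

\section{Profinite topologies}

\subsection{Definitions}

A \emph{topology} on a group $G$ will always be a Hausdorff group topology with a basis at $1$ made of finite index normal subgroups. It may be coarser than the full profinite topology. We write $\wh G$ for the associated completion and $\ov X$ for the closure of $X$ in $\wh G$. Subgroups and products carry the induced and product topologies.

A topology is \emph{effective} if the kernels of some computable sequence of morphisms to finite groups form a basis. Replacing $f_i$ by $f_1\times\dots\times f_i$ in Definition \ref{def:ecs} shows that an effectively conjugacy separable group has an effective topology with closed conjugacy classes. The converse holds for finitely generated groups, since the images of the morphisms can then be computed.

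A group with a topology is \emph{CSS} if its cyclic subgroups are closed. Call $g\in G$ \emph{rigid} if, for $\alpha\in\wh\Z$, the power $g^\alpha\in\wh G$ lies in $G$ only when $\alpha\in\Z$. Then $G$ is CSS if and only if its elements of infinite order are rigid. Indeed, a rigid element generates a closed subgroup. Conversely, if $g$ has infinite order and all the subgroups $\langle g^n\rangle$ are closed, then $\alpha\mapsto g^\alpha$ is injective and its image meets $G$ in $\langle g\rangle$.

An element is rigid as soon as it has a rigid image under a continuous morphism. Hence CSS passes to subgroups, to finite products and to finer topologies.

\subsection{Virtually special hyperbolic groups}

Let $\mathcal V$ be the class of hyperbolic virtually compact special groups. It contains the finitely generated virtually free groups. Groups in $\mathcal V$ are given their full profinite topology.

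\begin{fact}\label{fact}
\begin{enumerate}
\item Every $\Gamma\in\mathcal V$ is conjugacy separable, and $C_{\wh\Gamma}(g)=\ov{C_\Gamma(g)}$ for $g\in\Gamma$ \textup{(\cite[Theorem 1.1]{MZ}, \cite[Proposition 3.2 and Corollary 12.3]{Min1})}. Thus if $g,g'\in\Gamma$ and $x\in\wh\Gamma$ satisfy $xgx^{-1}=g'$, then $x\in d\,\ov{C_\Gamma(g)}$ for some $d\in\Gamma$ with $dgd^{-1}=g'$.
\item Quasiconvex subgroups of groups in $\mathcal V$ are closed \textup{\cite[Section 7]{HW}}. In particular, these groups are CSS, and finitely generated subgroups of finitely generated virtually free groups are closed.
\item Every finitely presented group is the quotient of a torsion-free group in $\mathcal V$ by a finitely generated normal subgroup \textup{\cite[Section 10]{HW}}.
\end{enumerate}
\end{fact}

\subsection{Graphs of groups}

Let $P$ be the fundamental group of a finite graph of groups whose vertex groups have topologies, and let $T$ be its Bass--Serre tree. A choice $j$ of an open normal subgroup in each vertex group is \emph{compatible} if, for each edge, the subgroups chosen at its two ends meet the edge group in the same subgroup. We assume that the edge groups are closed in the adjacent vertex groups, and that there are arbitrarily small compatible choices.

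The compatible choices form a directed set, and ``large $j$'' refers to small subgroups. Each $j$ defines a quotient graph of finite groups, with virtually free fundamental group $P_j$ and tree $T_j$. A subscript $j$ denotes images under $P\to P_j$ and $T\to T_j$. The preimages of the finite index normal subgroups of all the $P_j$ form a basis of the \emph{tree topology} on $P$.

\begin{lem}\label{lem:tree}
\begin{enumerate}
\item Each finite subtree of $T$ embeds in $T_j$ for large $j$. The tree topology is Hausdorff, and the vertex groups are closed and inherit their given topologies.
\item If $g\in P$ is hyperbolic, then for large $j$ so is $g_j$, and the axis of $g$ maps isomorphically onto that of $g_j$.
\item Hyperbolic elements are rigid. Hence $P$ is CSS if its vertex groups are.
\end{enumerate}
\end{lem}

\begin{proof}
Since edge groups are closed, two distinct edges at a vertex have distinct images for large $j$. A locally injective map of trees is injective, which gives the first claim. If $g$ moves a vertex $v$, then $g_j$ moves $v_j$ for large $j$. The rest of (1) follows, because the finite vertex groups embed in the residually finite groups $P_j$. For (2), apply (1) to the segment $[v,g^2v]$, with $v$ on the axis. For (3), some $g_j$ has infinite order, so it is rigid by Fact \ref{fact}(2).
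\end{proof}

\subsection{The rope trick}

Let $D$ and $G$ be groups with topologies, $L$ a closed subgroup of $D$, and $\varphi\colon L\to G$ a continuous surjection. Take two copies $D_1,D_2$ of $D$ and put
\[
R(D,L,\varphi)=D_1*_L(L\times G)*_LD_2 .
\]
Here $l\in L\leq D_1$ is identified with $(l,1)$, and $l\in L\leq D_2$ with $(l,\varphi(l))$. Both edge groups are closed. Open normal subgroups $M$ of $D$ and $U$ of $G$ with $\varphi(M\cap L)\subseteq U$ give the compatible choice $(M,(M\cap L)\times U,M)$. We only use these choices, which we write $j=(M,U)$. They are arbitrarily small, so $R(D,L,\varphi)$ has a tree topology. We identify $G$ with $1\times G$.

\begin{lem}\label{lem:rope}
Let $R=R(D,L,\varphi)$.
\begin{enumerate}
\item $G$ is a closed Frattini subgroup of $R$. Its open normal subgroups are exactly its intersections with the open normal subgroups of $R$.
\item If $D$ and $G$ are CSS, so is $R$.
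\item If $D$ is finitely presented, $L$ is finitely generated, and $\ker\varphi$ is the normal closure in $L$ of a finite set, then $R$ is finitely presented.
\end{enumerate}
\end{lem}

\begin{proof}
A non-trivial element of $G$ is not conjugate in $L\times G$ into an edge group, so it fixes only one vertex. An element conjugating it into $G$ must therefore lie in $L\times G$, and $G$ is Frattini. Given $U$, choose $j=(M,U)$ and a finite quotient of $R_j$ in which the vertex groups embed. Its kernel meets $G$ in $U$. The rest of (1) and (2) follows from Lemma \ref{lem:tree}.

For (3), let $X$ be a finite generating set of $L$. For $x\in X$, let $x_1,x_2$ be its copies in $D_1*D_2$, and put $g_x=x_1^{-1}x_2$. Let $R'$ be the quotient of $D_1*D_2$ by the relations $[x_1,g_y]=1$ for $x,y\in X$, and $r(g_x)=1$ for finitely many words $r$ that normally generate $\ker\varphi$. If a word $w$ is trivial in $L$, then in $R'$
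\[
1=w(x_2)=w(x_1)w(g_x)=w(g_x).
\]
So $\varphi(x)\mapsto g_x$ defines a morphism $G\to R'$. It extends to an inverse of the natural map $R'\to R$.
\end{proof}

\section{A criterion for conjugacy separability}

\begin{defn}
Let $Q$ be a group with a topology. A closed subgroup $A$ is \emph{firmly malnormal} if the following hold.
\begin{enumerate}
\item[(M1)] $\ov A$ is malnormal in $\wh Q$: if $x\in\wh Q\setminus\ov A$, then $\ov A\cap x\ov Ax^{-1}=1$.
\item[(M2)] If $a,b\in\ov A$, $q\in Q\setminus A$ and $aqb\in Q$, then $a\in A$.
\item[(M3)] An element of $Q$ that is conjugate in $\wh Q$ into $\ov A$ is conjugate in $Q$ into $A$.
\end{enumerate}
\end{defn}

The point of the next proposition is that $Q$ is not assumed to be conjugacy separable.

\begin{prop}\label{prop:crit}
Let $Q$ be a CSS group, $A$ a firmly malnormal subgroup, and $\varphi\colon A\to G$ a continuous surjection onto a group with closed conjugacy classes. Let $\pi\colon\Gamma\to Q$ be a surjection, with $\Gamma\in\mathcal V$ torsion-free. Put $L=\pi^{-1}(A)$ and $\psi=\varphi\pi\colon L\to G$. Then the conjugacy classes of $H=R(\Gamma,L,\psi)$ are closed in the tree topology.
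\end{prop}

\begin{proof}
Let $K=\ker\pi$. Since $\psi(K)=1$, the two copies of $K$ coincide in $H$ and form a normal subgroup. There are two continuous morphisms
\[
\rho\colon H\to\Gamma,\qquad\sigma\colon H\to R(Q,A,\varphi).
\]
The first is the identity on $\Gamma_1$ and $\Gamma_2$ and kills $G$. The second is the quotient by $K$. As $\rho$ is injective on $K$, the pair $(\rho,\sigma)$ is injective. We use the same letters for continuous morphisms and for their extensions to completions.

Centralizers of non-trivial elements of $\Gamma$ are cyclic, so Fact \ref{fact}(1) gives:
\begin{itemize}
\item[$(\dagger)$] Let $\gamma,\gamma'\in\Gamma\setminus\{1\}$ and $c\in\wh\Gamma$ satisfy $c\gamma c^{-1}=\gamma'$, and let $C_\Gamma(\gamma)=\langle r\rangle$. Then $c=dr^\alpha$, with $\alpha\in\wh\Z$, $d\in\Gamma$ and $d\gamma d^{-1}=\gamma'$.
\end{itemize}
Let $h,h'\in H$ be conjugate in $\wh H$. Since $H_j\in\mathcal V$, for each $j$ there is $c_j\in H_j$ with $c_jh_jc_j^{-1}=h'_j$. We show that $h$ and $h'$ are conjugate in $H$, and we may replace each of them by a conjugate along the way. By Lemma \ref{lem:tree}(2), they are both hyperbolic or both elliptic.

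\smallskip\noindent\emph{Hyperbolic elements.} Choose consecutive edges $e,f$ on the axis of $h$ that meet at a vertex of type $\Gamma_\varepsilon$, where $\varepsilon\in\{1,2\}$. For large $j$, the element $c_j$ maps the axis of $h_j$ to that of $h'_j$. Multiply $c_j$ by a power of $h'_j$ so that $c_je_j$ lies in the image of a fixed fundamental segment of the axis of $h'$. Finitely many positions remain. So there are edges $e',f'$ on the axis of $h'$ with $c_j(e_j,f_j)=(e'_j,f'_j)$ for a cofinal set of $j$.

After conjugating $h$ and $h'$, we may assume that $e=e'$ is the edge with stabilizer $L\leq\Gamma_\varepsilon$, and that $f=\delta e$ and $f'=\delta'e$ with $\delta,\delta'\in\Gamma_\varepsilon\setminus L$. Then $c_j\in L_j$ and $c_j\delta_j\in\delta'_jL_j$. By compactness there is $c\in\ov L\leq\ov{\Gamma_\varepsilon}$ with
\[
chc^{-1}=h',\qquad c\delta\in\delta'\,\ov L .
\]
Applying $\pi$ and (M2) gives $\pi(c)\in A$. Choose $l\in L$ with $\pi(l)=\pi(c)$, and replace $h'$ by $l^{-1}h'l$ and $c$ by $l^{-1}c$. Now $\pi(c)=1$, and therefore $\sigma(h)=\sigma(h')$.

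If $\rho(h)=1$, then $\rho(h')=1$ and $h=h'$. Otherwise write $c=dr^\alpha$ by applying $(\dagger)$ to $\rho(h)$ and $\rho(h')$. Then $\pi(r)^\alpha=\pi(d)^{-1}$ lies in $Q$. Since $\pi(r)$ is rigid or of finite order, $\pi(r)^\alpha=\pi(r)^n$ for an integer $n$. The element $k=dr^n$ belongs to $K$, and $khk^{-1}$ has the same images as $h'$ under $\rho$ and $\sigma$. So $khk^{-1}=h'$.

\smallskip\noindent\emph{Interior elements.} Call $(l,g)\in L\times G$ \emph{interior} if $g\neq1$ and $g$ is not conjugate to $\psi(l)$. The other elements of $L\times G$ are conjugate into $\Gamma_1$ or $\Gamma_2$.

Suppose that $h=(l,g)$ is interior and that $h'$ lies in one of the three vertex groups. Conjugacy classes of $G$ are closed, so $h_j$ is interior for large $j$, and it fixes only one vertex of $T_j$. Hence $h'=(l',g')$ lies in $L\times G$, and $c_j\in L_j\times G_j$. It follows that $g$ and $g'$ are conjugate in $G$, and that $clc^{-1}=l'$ for some $c\in\ov L$.

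It remains to conjugate $l$ to $l'$ inside $L$. We may assume $l\neq1$ and write $c=dr^\alpha$ as in $(\dagger)$. If $\pi(l)\neq1$, then $d\in L$ by (M1). If $\pi(l)=1$, then $\pi(r)$ has finite order. So $\pi(dr^n)=\pi(c)\in\ov A\cap Q=A$ for some integer $n$, and $dr^n\in L$ is the required conjugator.

\smallskip\noindent\emph{Elements of $\Gamma_1$ and $\Gamma_2$.} In the remaining case, $h$ and $h'$ lie in $\Gamma_1\cup\Gamma_2$. Their images under $\rho$ are conjugate in $\wh\Gamma$, hence in $\Gamma$. This settles the case where they lie in the same copy. Otherwise we may assume that they are the two copies of one element $\gamma\in\Gamma$.

Then $h_j$ fixes a vertex of type $\Gamma_1$ and a vertex of type $\Gamma_2$, and so it fixes the path between them. This path contains two edges of different types that meet at a vertex of type $L\times G$. The common stabilizer of two such edges is conjugate to $\{(l,1)\in L_j\times G_j:\psi_j(l)=1\}$. Apply the map induced by $\rho$ on $H_j$ and pass to the limit: $\gamma$ is conjugate in $\wh\Gamma$ to some $l\in\ov L$ with $\psi(l)=1$.

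By (M3), after conjugating $\gamma$ we may assume $\pi(\gamma)\in A$. If $\pi(\gamma)\neq1$, then (M1) shows that $\pi(\gamma)$ and $\pi(l)$ are conjugate in $\ov A$. So $\psi(\gamma)=1$ in all cases. The two copies of $\gamma$ are then equal in $H$.
\end{proof}

\section{Embeddings that respect a topology}

This section is devoted to the following statement.

\begin{prop}\label{prop:rf}
Let $G$ be a finitely generated re group with an effective topology. Then $G$ is a closed subgroup of a finitely presented group $Q$ with a topology, in such a way that the open normal subgroups of $G$ are exactly its intersections with the open normal subgroups of $Q$. If $G$ is CSS, so is $Q$.
\end{prop}

Write $G=F/N$, with $F$ free on a finite set $S$. Let $N_1\geq N_2\geq\cdots$ be the preimages in $F$ of a computable basis of the topology, and put $G_i=F/N_i$.

\subsection{A machine with finite models}

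Put $\Sigma=S\cup S^{-1}$. For a word $w=x_1\cdots x_n$ over $\Sigma$, let $[w]=x_n\cdots x_1\in F$.

We use a deterministic Turing machine with a read-only input tape and a work tape. Each tape is bounded by two markers $\$$, and each head lies between two cells and reads both. The work tape is initially empty. It can be lengthened, but never shortened.

On input $w$ the machine, in its initial state $z_0$, moves the input head from the left end to the right end. It then leaves $z_0$ for good and runs stages $i=1,2,\dots$ In stage $i$ it computes the table of $G_i$, evaluates $[w]$ in $G_i$ by one pass over the input, and rejects if the result is not $1$. Otherwise it produces the $i$-th term of an enumeration of the words $u$ with $[u]\in N$, and halts in the accepting state $z_a$ if this term is $w$. Thus $w$ is accepted exactly when $[w]\in N$. Moreover:
\begin{itemize}
\item[$(*)$] For each $i$ there is $b(i)$ such that every $w$ with $[w]\notin N_i$ is rejected with a work tape of length at most $b(i)$.
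\end{itemize}

We store the tapes in five stacks. Stacks 1 and 2 hold the parts of the input tape to the right and to the left of the head, with the nearest letter on top. Stacks 3 and 4 do the same for the work tape. Stack 5 is a reserve over a one-letter alphabet, from which a letter must be removed whenever a cell is added to the work tape.

Let $\mathcal A_1,\dots,\mathcal A_5$ be the stack alphabets, taken disjoint. Write $\$_k$ for the marker in $\mathcal A_k$, and $\dot x$ for the copy of $x\in\Sigma$ in $\mathcal A_1$. Let $\mathcal M=\mathcal A_1^*\times\dots\times\mathcal A_5^*$, where the top of a stack is the left end of a word. A \emph{configuration} is any pair $(z,m)$ with $z$ a state and $m\in\mathcal M$. It need not contain markers.

The instructions become finitely many \emph{rules} $(z,u)\to(z',u')$, each of which turns $(z,um)$ into $(z',u'm)$ for all $m$. Rules preserve the total number of letters. They never move, create or erase a marker, nor touch what lies beneath it. The classes of the equivalence relation generated by the rules will be called \emph{components}. They are finite.

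Let $X$ be the right $(\mathcal M\times F)$-set generated by the states and two further symbols $p,q$, subject to the following finitely many relations:
\begin{gather*}
zu=z'u'\ \text{ for each rule},\qquad z_a=p,\qquad q=z_0\$_2\$_3\$_4,\qquad q\$_1=p,\\
q\dot x=qx\quad(x\in\Sigma),\qquad qa=q\quad(a\in\mathcal A_2\cup\dots\cup\mathcal A_5),\\
pa=p\quad(a\in\mathcal A_1\cup\dots\cup\mathcal A_5).
\end{gather*}
Its points are classes of triples $(z,m,f)$, with $z$ a generator. An \emph{invariant} is a function on $X$ whose value at $(z,m,f)$ depends only on $z$ and on the image of $(m,f)$ under some morphism to a finite monoid.

\begin{lem}\label{lem:set}
\begin{enumerate}
\item $N$ fixes $p$.
\item For each $i$, some invariant sends each $pf$ to the image of $f$ in $G_i$.
\item Any two points of $X$ are distinguished by an invariant. Each point outside $pF$ is distinguished from all the points of $pF$ by a single invariant.
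\end{enumerate}
\end{lem}

\begin{proof}
Let $[w]\in N$, and let $r\in\mathcal A_5^*$ be long enough for the run on $w$. For some $m\in\mathcal M$,
\[
p[w]=q\,\dot w\$_1=z_0\,\dot w\$_1\$_2\$_3\$_4r=z_am=pm=p .
\]
This proves (1). We now define three families of invariants. Below, $P$ is any finite quotient of $F$, and $\bot$ is a new symbol.

Call a component \emph{idle} if it contains no configuration of the form $(z_a,m)$ or $(z_0,\$_2\$_3\$_4m)$. If $\mathcal K$ is idle, each set $\mathcal K\times\{f\}$ is a point of $X$. All the other points of $X$ lie in $pF\cup qF$. Since $\mathcal K$ is finite, we get an invariant by taking the image of $f$ in $P$ on $\mathcal K\times F$, and $\bot$ elsewhere. This is the first family.

The \emph{input} of a configuration consists of the letters above the first marker of stack 2, in reverse order, followed by the letters above the first marker of stack 1. If a stack has no marker, we use all of it. The input of $(q,m)$ is defined from stack 1 alone. For a triple $(z,m,f)$ with $z\neq p$ and input $w$, put $\mu=[w]f$. Every relation that does not involve $p$ preserves $\mu$.

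Let $\mathcal U$ be the set of triples with $z\in\{q,z_0\}$ and no marker in stack 1. It is a union of classes, because the machine leaves $z_0$ only on reading $\$_1$, and never enters $z_0$ from another state. The second family takes the image of $\mu$ in $P$ on $\mathcal U$, and $\bot$ elsewhere.

A configuration with markers in each of the first four stacks determines a position of the Turing machine, by forgetting the reserve and all that lies beneath the first markers. Let $\mathcal R_i$ be the set of those from whose position the machine eventually rejects, with a work tape of length at most $b(i)$. By determinism, $\mathcal R_i$ is a union of components and contains no accepting configuration.

Membership in $\mathcal R_i$ depends only on the state and on the image of $m$ in a finite monoid. To see this, recall that the work tape never shrinks. The relevant positions can thus be written $uyu'$, where $uu'$ is the input, and the letter $y$, from a finite alphabet, records the state, the work tape and the work head. A two-way finite automaton can locate $y$ and then simulate the machine until it halts or exceeds the bound $b(i)$. So these positions form a regular language \cite{She}, which gives the claim.

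Define $\theta_i$ to be $\bot$ on $\mathcal U$. Let it be the image of $\mu$ in $G_i$ on $\mathcal R_i\times F$ and on the triples $(q,m,f)\notin\mathcal U$. Let it be the image of $f$ in $G_i$ on all other triples. It respects the relation $q=z_0\$_2\$_3\$_4$: by $(*)$, an initial position that does not give a configuration of $\mathcal R_i$ has an input $w$ with $[w]\in N_i$, so that $\mu$ and $f$ agree in $G_i$. It respects $q\$_1=p$ because the input is then empty, and $z_a=p$ because $\mathcal R_i$ contains no accepting configuration. The other relations are immediate. This third family proves (2).

The first family distinguishes the idle points from each other and from $pF\cup qF$. The second distinguishes the points of $qF$ from each other and from $pF$. The third distinguishes the points of $pF$, by (1) and because $\bigcap N_i=N$. This proves (3).
\end{proof}

\subsection{A finitely presented module}

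\begin{lem}\label{lem:mod}
There are a finite direct product $W$ of finitely generated virtually free groups, a finitely presented right $\FF_2[W\times F]$-module $V$, and a vector $v\in V$ fixed by $N$, with the following properties.
\begin{enumerate}
\item For the topology defined by its finite quotient modules, $V$ is Hausdorff and $\Omega=vF$ is closed.
\item For each $i$, there is a finite quotient module in which the image of $vf$ determines the image of $f$ in $G_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W_k$ be the free product of groups of order two indexed by $\mathcal A_k\cup\{\#_k\}$, where $\#_k$ is a new letter, and let $W=W_1\times\dots\times W_5$. In $\FF_2[W_k]$, use each letter to denote the sum of $1$ and the corresponding involution. The letters then have square zero, and the words with no two equal consecutive letters form a basis.

Let $\iota$ be the substitution $a\mapsto a\#_k$, for $a\in\mathcal A_k$. Define $V$ by taking the generators $z$ of $X$, the relations $z\#_k=0$ for all $z$ and $k$, and the relations of $X$ with $\iota$ applied to the stack letters.

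Let $Y_k$ be the set of basis words that begin neither with $\#_k$ nor with any $a\#_k$, and let $Y=Y_1\times\dots\times Y_5$. The basis words that do not begin with $\#_k$ are exactly the words $\iota(m)y$ with $m\in\mathcal A_k^*$ and $y\in Y_k$, and this expression is unique. So, modulo the relations $z\#_k=0$, the elements $z\,\iota(m)yf$ form a basis.

Multiply one of the remaining relations by a tuple of basis words. If one of these words begins with $\#_k$, both sides vanish. Otherwise the tuple is $\iota(m)y$, and we obtain the corresponding relation of $X$ multiplied by $m$, followed by $y$. Hence $V$ has basis $X\times Y$. Let $v=(p,1)$, where $1$ is the tuple of empty words.

Let $\theta\colon X\to Z$ be a finite tuple of invariants, with $Z$ finite, and let $Y_0\subseteq Y$ be finite. Consider the linear map $\Theta\colon V\to\FF_2[Z\times Y_0]$ that sends $(x,y)$ to $(\theta(x),y)$ if $y\in Y_0$, and to $0$ otherwise. For a tuple $n$ of arbitrary words, $\Theta(znf)$ depends only on $z$ and on the image of $(n,f)$ in a finite monoid. This is because $\iota(\mathcal L)y$ is a regular language whenever $\mathcal L$ is. If $(n,f)$ and $(n',f')$ have the same image, then $znf-zn'f'$ generates a submodule of $\ker\Theta$. Therefore $\Theta$ factors through a finite quotient module.

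Given $w\in V$, take $Y_0$ to contain $1$ and the $Y$-coordinates of the support of $w$. By Lemma \ref{lem:set}(3), we can take $\theta$ to distinguish the $X$-coordinates of this support from each other, and those outside $pF$ from all of $pF$. Then $\Theta(w)\neq0$ if $w\neq0$, and $\Theta(w)\notin\Theta(\Omega)$ if $w\notin\Omega$. This gives (1), and (2) follows from Lemma \ref{lem:set}(2).
\end{proof}

\subsection{A finitely presented group}

Put $\Lambda_0=W\times F$, let $\Delta$ be the diagonal of $\Lambda_0\times\Lambda_0$, and let
\[
\Lambda=\langle\Lambda_0\times\Lambda_0,\ e_1,e_2\mid[e_1,\Delta]=[e_2,\Delta]=1\rangle .
\]
This finitely presented group acts on $V^2$. The group $\Lambda_0\times\Lambda_0$ acts coordinatewise, and
\[
(w,w')e_1=(w,w+w'),\qquad(w,w')e_2=(w+w',w').
\]
We regard $F$ as a subgroup of the first factor $\Lambda_0$, and $\Omega$ as a subset of the first factor $V$.

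\begin{lem}
The group $P=V^2\rtimes\Lambda$ is finitely presented.
\end{lem}

\begin{proof}
Add to $\Lambda$ two involutions $z^{(1)},z^{(2)}$ for each generator $z$ of $V$. Impose that $z^{(1)}$ centralize the second factor $\Lambda_0$, that $z^{(2)}$ centralize the first, and that $[y^{(1)},z^{(2)}]=1$ for all generators $y,z$. Impose the formulas for the action of $e_1,e_2$ on these involutions. Finally, impose the defining relations of $V$ in each copy, with their terms in any order. These are finitely many relations.

Let $V_k$ be generated by the $\Delta$-conjugates of the elements $z^{(k)}$. It is normalized by $\Lambda_0\times\Lambda_0$. Conjugating $[y^{(1)},z^{(2)}]=1$ by this group gives $[V_1,V_2]=1$. The element $e_1$ centralizes $V_2$, and conjugates $(y^{(1)})^\lambda$ to $(y^{(1)})^\lambda(y^{(2)})^\lambda$ for $\lambda\in\Delta$. So this product also centralizes $V_2$, and $V_2$ is abelian. By symmetry $V_1$ is abelian. Each $V_k$ is therefore a quotient of the module $V$, and $V_1V_2$ is normal with quotient $\Lambda$. The natural surjection onto $P$ is thus an isomorphism.
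\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rf}]
In its full profinite topology, $\Lambda_0\times\Lambda_0$ is CSS, and $\Delta$ and $F$ are closed. By Lemma \ref{lem:tree}, $\Lambda$ is CSS and $F$ is closed for the tree topology, and hence for the full profinite topology of $\Lambda$. Give $P$ the topology defined by its finite quotients $P_j=V_j^2\rtimes\Lambda_j$, where $V_j$ is a finite quotient module of $V$. Then $\Lambda$ and $F$ are closed in $P$, and $P$ is CSS because $V^2$ is a torsion group.

Let $D=\langle P,t\mid[t,\Lambda]=1\rangle$, with its tree topology. It is finitely presented and CSS. We have $D=B\rtimes P$, where $B$ is free on the elements $t_w=w^{-1}tw$, for $w\in V^2$. In the same way $D_j=B_j\rtimes P_j$, where $B_j$ has a basis indexed by $V_j^2$.

Let $B_0$ be generated by the elements $t_w^{-1}t_{w'}$ with $w,w'\in\Omega$. It consists of the reduced words $t_{w_1}^{-1}t_{w_2}\cdots t_{w_{2n-1}}^{-1}t_{w_{2n}}$ with all $w_k\in\Omega$. Put $L=B_0\rtimes F$. This group is generated by $F$ and the elements $t_v^{-1}t_{vs}$, for $s\in S$.

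The subgroup $L$ is closed. Indeed, let $bx\notin L$, with $b\in B$ and $x\in P$. If $x\notin F$, then $x_j\notin F_j$ for large $j$. If $b\notin B_0$, then for large $j$ the indices occurring in $b$ remain distinct, and those outside $\Omega$ remain outside $\Omega_j$, so $b_j$ is not in the image of $B_0$. In both cases $b_jx_j\notin L_j$, and $L_j$ is closed in $D_j$ by Fact \ref{fact}(2).

By Lemma \ref{lem:mod}, $\Omega$ is identified with $G$ through $g\mapsto vg$. The assignment $t_{vg}\mapsto g^{-1}$ gives a morphism on $B_0$ that sends
\[
c(g,g')=t_{vg}^{-1}t_{vg'}\quad\text{to}\quad gg'^{-1}.
\]
It is invariant under $F$, so it extends to a surjection $\varphi\colon L\to G$ that kills $F$. Modulo the normal closure of $F$, we have
\[
c(g,1)c(g',1)=c(gg',g')c(g',1)=c(gg',1).
\]
The elements $c(g,1)$ generate $B_0$, so $g\mapsto c(g,1)$ induces an inverse to $\varphi$ on this quotient. Hence $\ker\varphi$ is the normal closure of $S$.

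By Lemma \ref{lem:mod}(2), the map $L\to G_i$ induced by $\varphi$ factors through $L_j$ for large $j$, by the same formula. Its kernel in $L_j$ has finite index and is closed by Fact \ref{fact}(2), so it is open in $L_j$. Thus $\varphi$ is continuous. By Lemma \ref{lem:rope}, the group $Q=R(D,L,\varphi)$ has the required properties.
\end{proof}

\section{Malnormal embeddings}

We now improve Proposition \ref{prop:rf} by applying it twice.

\begin{prop}\label{prop:mal}
Let $A$ be a finitely generated re group with an effective topology. Then $A$, with this topology, is a firmly malnormal subgroup of a finitely presented group $Q$ with a topology. If $A$ is CSS, so is $Q$.
\end{prop}

\subsection{A relative Rips construction}

Embed $A$ in $Q_0=\langle Y\mid\mathcal R\rangle$ by Proposition \ref{prop:rf}, with $Y$ finite and $\mathcal R$ a finite set of non-empty reduced words. Let $S$ be a finite generating set of $A$ with $1\notin S$, and let $w_s$ be a word over $Y$ representing $s\in S$. Take two new letters $a,b$, and consider the finite list of words
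\[
r\quad(r\in\mathcal R),\qquad s^{-1}w_s\quad(s\in S),\qquad y^{\pm1}ay^{\mp1},\ y^{\pm1}by^{\mp1}\quad(y\in Y).
\]
To each word $t$ in this list attach the relator $tW_t$, where $W_t=\prod_{n\in I_t}(ab)^nab^2$, and the $I_t$ are consecutive disjoint intervals of positive integers of a common length $\ell$, the first starting at $1$.

For a morphism $A\to A'$ that kills no element of $S$, let $E(A')$ be the quotient by these relators of the free product of $A'$ and the infinite cyclic groups on $Y\cup\{a,b\}$. Lengths and subwords will refer to whole syllables in this free product. The word \emph{relator} will include inverses and cyclic permutations.

As in \cite{Rips}, relators have length at least $\ell^2$, while pieces have length $O(\ell)$ independently of $A'$. Fix $\ell$ so large that the relators have length at least $1000$ and satisfy $C'(1/100)$, and that $W_t$ makes up at least $99\%$ of $tW_t$. No relator is a proper power. Greendlinger's lemma for free products \cite[Theorem V.9.3]{LS} gives:
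\begin{itemize}
\item[(G)] A non-empty reduced word that is trivial in $E(A')$ shares a subword of length at least $0.9|r|$ with some relator $r$.
\end{itemize}
In particular, the free factors embed. Put $E=E(A)$, and $E_U=E(A/U)$ for the open normal subgroups $U$ of $A$ that avoid $S$. A quotient of a free product of finitely many finite or cyclic groups by finitely many $C'(1/6)$ relators is hyperbolic \cite{Pan} and acts geometrically on a CAT(0) cube complex \cite{MS}. By Agol's theorem \cite{Agol}, $E_U\in\mathcal V$.

\begin{lem}\label{lem:sc}
\begin{enumerate}
\item Each non-trivial element of $E(\wh A)=\wh A*_AE$ survives in $E_U$ for small $U$.
\item $A/U$ is malnormal in $E_U$.
\item An element of $E$ that is not conjugate into $A$ has infinite order in $E_U$ for small $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a reduced word \emph{short} if it shares no subword of length greater than $0.6|r|$ with any relator $r$. A word of minimal length representing a given element is short. A short word over $\wh A$ remains reduced and short modulo small $U$, since only finitely many syllables need to be kept distinct from each other and from $1$. With (G), this proves (1).

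For (2), suppose that $xgx^{-1}g'=1$, with $g,g'\in A/U$ non-trivial and $x\notin A/U$. We may take $x$ of minimal length in its double coset. Then $x$ is short and the word $xgx^{-1}g'$ is reduced. The subword given by (G) has at most $0.6|r|$ syllables in each of $x$ and $x^{-1}$. So it contains $x_0gx_0^{-1}$ for some word $x_0$ with $|x_0|\geq0.3|r|-2$. This is impossible, because $99\%$ of the syllables of $r$ are powers of $a$ and $b$ with exponents of the same sign.

For (3), let $w$ have minimal length in the conjugacy class. If $|w|=1$, then $w$ lies in an infinite cyclic factor, and we are done. Otherwise all the cyclic permutations of $w$ are reduced and short, and they remain so modulo small $U$. If $w^n=1$ in $E_U$ with $n\geq1$, then (G) gives a subword $u$ of $w^n$ and of a relator $r$, with $|u|\geq0.9|r|$. Shortness forces $|w|\leq0.6|r|$. So the prefix of $u$ of length $|u|-|w|\geq0.3|r|$ occurs at two different places in $r$. As $r$ is not a proper power, this prefix is a piece, contradicting $C'(1/100)$.
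\end{proof}

Give $E$ the topology defined by the finite quotients of the groups $E_U$. It is Hausdorff by Lemma \ref{lem:sc}(1), and it induces the given topology on $A$. It is effective, because finite presentations of the $E_U$ can be computed as $U$ runs through a computable basis.

\begin{lem}\label{lem:E}
$A$ is firmly malnormal in $E$. If $A$ is CSS, so is $E$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:sc}(1), the natural map $\wh A*_AE\to\wh E$ is injective. Closedness of $A$ and (M2) follow from the normal form theorem for amalgams.

Suppose that $x\in\wh E$ conjugates a non-trivial element $g\in\ov A$ into $\ov A$. For small $U$, the image of $g$ in $A/U$ is non-trivial. By Fact \ref{fact}(1) and Lemma \ref{lem:sc}(2), the image of $x$ in $\wh{E_U}$ lies in the finite group $A/U$. Hence $x\in\ov A$, which is (M1).

An element of $E$ that is conjugate into $\ov A$ has finite order in each $E_U$, so (M3) follows from Lemma \ref{lem:sc}(3). That statement and Fact \ref{fact}(2) also show that elements not conjugate into $A$ are rigid. This gives the last claim.
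\end{proof}

\subsection{Restoring a finite presentation}

\begin{proof}[Proof of Proposition \ref{prop:mal}]
The relators show that $E$ is generated by $Y\cup\{a,b\}$, that $L=\langle a,b\rangle$ is normal, and that $E/L=Q_0$. The projection $\pi_0\colon E\to Q_0$ is the identity on $A$. It is continuous, since its composite with any continuous finite quotient of $Q_0$ factors through some $E_U$. So $L$ is closed. As $E$ and $Q_0$ induce the same topology on $A$, the map $\pi_0$ is injective on $\ov A$, and $\ov A\cap\ov L=1$.

The group $L$ is finitely generated and re, and its topology is effective. Embed it in a finitely presented group $D$ by Proposition \ref{prop:rf}, and put
\[
Q=E*_LD .
\]
Since $L$ is finitely generated and $E/L$ is finitely presented, $E$ is obtained from $L$ by adding finitely many generators and relations. Hence $Q$ is finitely presented.

There are arbitrarily small compatible choices. Indeed, given open normal subgroups $M_E$ of $E$ and $M_D$ of $D$, first shrink $M_E$ so that $M_E\cap L\subseteq M_D$. Then intersect $M_D$ with an open normal subgroup of $D$ that meets $L$ exactly in $M_E\cap L$. So $Q$ has a tree topology. If $A$ is CSS, then so are $E$, $L$, $D$ and $Q$.

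We claim that if $1\neq g\in\ov A$ and $x\in\wh Q$ satisfy $xgx^{-1}\in\ov E\cup\ov D$, then $x\in\ov E$. For large $j$, the element $g_j$ lies outside the normal subgroup $L_j$ of $E_j$. It therefore fixes only the base vertex of type $E$ in $T_j$. So every element of $Q_j$ that conjugates $g_j$ into $E_j\cup D_j$ lies in the finite group $E_j$. By Fact \ref{fact}(1), the image of $x$ in $\wh{Q_j}$ lies in $E_j$ too. This proves the claim.

The subgroup $A$ is closed in $Q$, and (M1) follows from the claim and Lemma \ref{lem:E}. An element of $Q$ that is conjugate into $\ov A$ has finite order in every $Q_j$. It is thus elliptic, and we may assume that it lies in $E\cup D$. The claim and Lemma \ref{lem:E} now give (M3).

For (M2), let $gqg'=q'$, with $g,g'\in\ov A$, $q\in Q\setminus A$ and $q'\in Q$. As $E$ is closed, $q\in E$ if and only if $q'\in E$, and in that case Lemma \ref{lem:E} applies. Otherwise let $v$ be the vertex with stabilizer $E$. The segments $[v,qv]$ and $[v,q'v]$ begin with edges $eL$ and $e'L$, where $e,e'\in E$. For large $j$ both segments embed in $T_j$, and $g_j$ maps the first onto the second. Hence $ge\in e'\ov L$, and $\pi_0(g)=\pi_0(e'e^{-1})\in Q_0$. Since $A$ is closed in $Q_0$ and $\pi_0$ is injective on $\ov A$, we conclude that $g\in A$.
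\end{proof}

\section{Main embedding results}

The conditions of Theorem \ref{thm:main} are necessary by the argument of the introduction, which applies to any computable embedding. We prove that they are sufficient, first for finitely generated groups.

\subsection{Finitely generated groups}

A conjugacy separable group need not be CSS, so we apply Proposition \ref{prop:mal} to a group that maps onto it.

\begin{proof}[Proof of Theorem \ref{thm:main} for finitely generated groups]
Let $G=F/N$ be re, with $F$ free of finite rank, and give $G$ an effective topology with closed conjugacy classes. The double $A=F*_NF$ is finitely generated and re. Let $\varphi\colon A\to G$ be the natural map on the first copy of $F$ and trivial on the second. Its kernel is the normal closure of a basis of the second copy.

The quotient $A\to G*G$ has kernel $N$, on which the folding map $A\to F$ is injective. So $A$ embeds in $F\times(G*G)$. Give $F$ its full profinite topology and $G*G$ its tree topology. The topology induced on $A$ is effective, and $\varphi$ is continuous.

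The group $A$ is CSS. An element with non-trivial image in $F$ is rigid. Any other non-trivial element maps to a non-trivial element of the kernel of the folding map $G*G\to G$. This image is hyperbolic, hence rigid by Lemma \ref{lem:tree}(3).

By Proposition \ref{prop:mal}, $A$ is firmly malnormal in a finitely presented CSS group $Q$. By Fact \ref{fact}(3), there is a surjection $\pi\colon\Gamma\to Q$ with finitely generated kernel, where $\Gamma\in\mathcal V$ is torsion-free. Then $L=\pi^{-1}(A)$ is finitely generated, and the kernel of $\varphi\pi\colon L\to G$ is the normal closure of a finite set. Put
\[
H=R(\Gamma,L,\varphi\pi).
\]
By Lemma \ref{lem:rope}, $H$ is finitely presented and contains $G$ as a Frattini subgroup. By Proposition \ref{prop:crit}, it is conjugacy separable.
\end{proof}

\subsection{Countable groups}

As in Wilson's embedding theorem for residually finite groups \cite{Wil}, we use generators that converge to $1$.

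\begin{lem}\label{lem:null}
A countable, re, effectively conjugacy separable group $G$ has a computable Frattini embedding in an re group $C=\langle g_1,g_2,\dots\rangle$ with the following properties.
\begin{enumerate}
\item $C$ has a topology with closed conjugacy classes and a basis $C=U_0\geq U_1\geq\cdots$ for which the surjections $C\to C/U_i$ are uniformly computable.
\item There is a computable non-decreasing unbounded function $i(k)$ such that $g_l\in U_{i(k)}$ for all $l>k$.
\end{enumerate}
\end{lem}

\begin{proof}
Taking products, we may assume that the morphisms $f_i\colon G\to G_i$ of Definition \ref{def:ecs} commute with computable projections $G_{i+1}\to G_i$. Their images need not be computable, so we enlarge $G$ to $C=G*G_1*G_2*\cdots$. Map $C$ onto $P_i=G_1*\dots*G_i$ by $f_i$ on $G$, by the identity on $G_k$ for $k\leq i$, and by the projection to $G_i$ on $G_k$ for $k>i$. This map factors through $P_{i+1}$.

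By the conjugacy criterion for free products \cite[Theorem IV.1.4]{LS}, non-conjugate elements of $C$ remain non-conjugate in $P_i$ for large $i$, and hence in a finite quotient of $P_i$. Let $U_i$ be the preimage of the intersection of the subgroups of index at most $i$ in $P_i$. Each finite quotient of each $P_i$ factors through some $C/U_n$. This gives (1).

Let $c_0,c_1,\dots$ be the natural generators of $C$. For each $k$, a search finds a finite transversal $T_k$ of $U_{k+1}$ in $U_k$, and an expression $c_k=t_0\cdots t_{k-1}r_k$ with $t_m\in T_m$ and $r_k\in U_k$. Listing $T_0,r_0,T_1,r_1,\dots$ gives generators that satisfy (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for countable groups]
It suffices to give a computable Frattini embedding of the group $C$ of Lemma \ref{lem:null} in a finitely generated, re, effectively conjugacy separable group.

Let $F$ be free on $a,b,c$, and put $u_n=a^nb^nc^n$ for $n\geq1$. A cyclically reduced word in the $u_n$ can be read off from the $b$-syllables of its cyclic reduction in $F$. So any set of these elements freely generates a Frattini subgroup that is closed under taking roots, and such a subgroup is malnormal.

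For a finitely generated malnormal subgroup $B'$ of $F$ we use three known facts. The double cosets $B'qB'$ are closed \cite{Nib}. Property (M3) holds \cite[Theorem A]{RZ}. The closure of $B'$ is malnormal in $\wh F$ \cite[Theorem 3.3]{WZ}.

Start with $n_1=1$ and $M_0=F$. Given $n_1<\dots<n_k$, put $B_k=\langle u_{n_1},\dots,u_{n_k}\rangle$, and define $\varphi$ on $B_k$ by $\varphi(u_{n_l})=g_l$. Choose a finite index normal subgroup $M_k\leq M_{k-1}$ of $F$, contained in all subgroups of index at most $k$, such that:
\begin{enumerate}
\item[(a)] for $q,q'$ of length at most $k$, each of the statements ``$q'\notin B_kqB_k$'' and ``$q$ is not conjugate into $B_k$'' holds in $F/M_k$ if it holds in $F$;
\item[(b)] if $u\in B_k$ and $xux^{-1}\in B_kM_k$, then $u\in M_{k-1}$ or $x\in B_kM_{k-1}$;
\item[(c)] $\varphi(B_k\cap M_k)\subseteq U_{i(k)}$.
\end{enumerate}
Each condition holds for all sufficiently small $M_k$. For (a) this follows from the first two facts, for (b) from the third and compactness, and for (c) from Fact \ref{fact}(2). The conditions are decidable, using Stallings graphs for (a), so $M_k$ can be found by a search. Now let $n_{k+1}>n_k$ be a multiple of $|F/M_k|$.

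Put $B=\bigcup B_k$. Since $u_{n_l}\in M_k$ for $l>k$, we have $BM_k=B_kM_k$. By (a), $B$ and its double cosets are closed, and (M3) holds. By (b), (M1) holds. For (M2), suppose that $xqy\in F$, with $x,y\in\ov B$ and $q\in F\setminus B$. Then $xqy=x_0qy_0$ for some $x_0,y_0\in B$, and (M1) forces $x=x_0$. So $B$ is firmly malnormal in $F$.

Deleting the letters $u_{n_l}$ with $l>k$ from an element of $B$ changes neither its class modulo $M_k$ nor its image in $C/U_{i(k)}$. Hence (c) gives $\varphi(B\cap M_k)\subseteq U_{i(k)}$, and the surjection $\varphi\colon B\to C$ is continuous.

Apply Proposition \ref{prop:crit} with $\Gamma=Q=F$. The group $R=R(F,B,\varphi)$ has closed conjugacy classes, and $C$ is a Frattini subgroup by Lemma \ref{lem:rope}. Each $g_k$ is the quotient of the two copies of $u_{n_k}$. So $R$ is generated by the two copies of $F$, the embedding of $C$ is computable, and $R$ is re. Finally, the choices $j=(M_k,U_{i(k)})$ are cofinal, and finite presentations of the corresponding groups $R_j$ can be computed. Hence the topology of $R$ is effective.
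\end{proof}

\subsection{Linear groups}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $R$ be a finitely generated commutative ring, $\mathfrak m$ a maximal ideal, and $O=R_{\mathfrak m}$. The rings $O/\mathfrak m^kO=R/\mathfrak m^k$ are finite. We first recall why the reductions to these rings separate the conjugacy classes of $\GL_n(O)$.

Given $X,Y\in\GL_n(O)$, consider the linear map $\lambda(Z)=ZX-YZ$ on $M_n(O)$. By the Artin--Rees lemma, there is $k\geq1$ with
\[
\lambda(M_n(O))\cap\mathfrak m^kM_n(O)\subseteq\lambda(\mathfrak mM_n(O)).
\]
If $X$ and $Y$ are conjugate modulo $\mathfrak m^k$, lift a conjugator to $Z\in\GL_n(O)$. Then $\lambda(Z)=\lambda(Z')$ for some $Z'\in\mathfrak mM_n(O)$. The matrix $Z-Z'$ is invertible and conjugates $X$ to $Y$.

Enumerate all triples $(R,\mathfrak m,n)$, with $R$ given by a finite presentation and $\mathfrak m$ by a surjection onto a finite field. Let $G$ be the restricted direct product of the groups $\GL_n(R_{\mathfrak m})$, generated by all their elements. Ideal membership is decidable in polynomial rings over $\Z$. So equality in $R_{\mathfrak m}$ is recursively enumerable and the rings $R/\mathfrak m^k$ are computable, uniformly in the data. Thus $G$ is re and effectively conjugacy separable. By Theorem \ref{thm:main}, it embeds in a finitely presented conjugacy separable group.

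Given $R$, choose finitely many distinct maximal ideals $\mathfrak m_t$ such that each associated prime of $R$ lies in one of them. Then $R$ embeds in $\prod_tR_{\mathfrak m_t}$, and so $\GL_n(R)$ embeds in $G$.
\end{proof}

Theorem \ref{thm:main} shows that the finitely generated subgroups of finitely presented conjugacy separable groups, Frattini or not, are those of the re effectively conjugacy separable groups. This description still refers to an overgroup.

\begin{problem}
Characterize these subgroups in terms of their own finite quotients.
\end{problem}

\end{document}
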